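\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumitem}

\newcommand{\myparagraph}[1]{\smallskip\noindent\textbf{\textit{#1. }}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operator­name{id}}
\renewcommand{\id}{\mathrm{id}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{invariant}{Invariant}

\title{Deterministic Parallel Batch-Dynamic Minimum Cuts\\
with Polylogarithmic Work per Update and Low Depth\\
for Cuts of Polylogarithmic Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic parallel algorithm that maintains an exact minimum cut of size at most $k$ in a multigraph under batches of edge insertions and deletions. It takes $(k\log n)^{O(1)}$ amortized work per edge and $(k\log n)^{O(1)}$ depth per batch. With random sampling, it maintains a $(1+\eps)$-approximate minimum cut of a weighted graph, with work per edge and depth per batch polynomial in $\log n$ and $1/\eps$. The best published algorithms for these problems, due to El-Hayek, Henzinger, and Li [SODA'26], are sequential and take $n^{o(1)}$ time per update.

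The algorithm has three parts, all deterministic and parallel. The first maintains the bridges of a graph. The second maintains a greedy tree packing. The third, which contains the main new idea, maintains a minimum $1$-respecting cut while both the graph and its spanning tree change arbitrarily. It removes the factor $\sqrt n$ that this step has cost since Thorup's algorithm [STOC'01].
\end{abstract}

\section{Introduction}

A minimum cut of an undirected graph is a partition of its vertices into two nonempty sides that minimizes the total weight $\lambda$ of the edges between them. For a graph that is given once, the problem is well understood. Karger~\cite{Kar00} solved it in near-linear time by packing spanning trees and searching the cuts that cross a tree at most twice. Geissmann and Gianinazzi~\cite{GG18} obtained near-linear work in polylogarithmic depth. Anderson and Blelloch~\cite{AB21} lowered the work to $O(m\log^2 n)$, the sequential bound of Gawrychowski, Mozes, and Weimann~\cite{GMW20}. They closed by asking for a deterministic near-linear algorithm, which Henzinger, Li, Rao, and Wang~\cite{HLRW24} later found.

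The rake-compress trees behind the algorithm of~\cite{AB21} were parallelized with a stronger goal in mind. A \emph{batch-dynamic} algorithm receives batches of $b$ edge updates, and should process each in $b\,\mathrm{polylog}\,n$ work and polylogarithmic depth. Such an algorithm is at once a near-linear parallel algorithm and a polylogarithmic dynamic one. The goal has been reached for trees~\cite{AABDW20,AB24}, connectivity~\cite{AABD19}, and minimum spanning forests~\cite{TDS22}.

For minimum cut, published algorithms miss this goal even on one processor. Polylogarithmic update time suffices to test whether $\lambda\ge1$ or $\lambda\ge2$~\cite{HLT01,MPY26}, and to estimate $\lambda$ within a constant factor~\cite{TK00}. Thorup~\cite{Tho07} maintained an exact minimum cut of size at most $k$ in $\tO(k^{14.5}\sqrt n)$ time per update, and de Vos and Christiansen~\cite{dVC25} reduced this to $\tO(k^{5.5}\sqrt n)$. Algorithms based on expander decompositions achieve $n^{o(1)}$ time. Jin, Sun, and Thorup~\cite{JST24} handle $k=(\log n)^{o(1)}$. El-Hayek, Henzinger, and Li~\cite{EHL25,EHL26} handle $k$ up to $2^{\log^{3/4-c}n}$ for any $c>0$, and $(1+\eps)$-approximation in weighted graphs. For exact cuts of unrestricted size the published bounds are polynomial in $n$~\cite{GHNSTW23,KK26}.

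We reach the batch-dynamic goal for all cuts of polylogarithmic size, without randomization.

\begin{theorem}\label{thm:main}
For every $k\ge1$ there is a deterministic algorithm that maintains an unweighted multigraph on $n$ vertices, initially without edges, under batches of edge insertions and deletions. After each batch it reports the edges of a minimum cut, or reports correctly that $\lambda>k$. Any sequence of batches with $u$ updates in total takes $(n+u)(k\log n)^{O(1)}$ work, and every batch takes $(k\log n)^{O(1)}$ depth.
\end{theorem}

\noindent Thorup's approach is to maintain a packing of spanning trees, and for each tree the smallest cut that crosses it exactly once, called a minimum \emph{$1$-respecting} cut. We follow this outline with three new components. They operate on \emph{ternary} multigraphs, in which each vertex has at most three distinct neighbors; Section~\ref{sec:prelim} explains why this loses nothing. The first component is a deterministic parallel counterpart of the bridge-finding structure of Holm, de Lichtenberg, and Thorup~\cite{HLT01} (Section~\ref{sec:bridges}).

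\begin{theorem}\label{thm:bridges}
A spanning forest of a ternary multigraph can be maintained deterministically in $\tO(n+u)$ total work for $u$ updates and $\tO(1)$ depth per batch. A read-only query decides in $\tO(1)$ time whether two vertices are $2$-edge-connected.
\end{theorem}

\noindent The second component uses it to maintain the tree packing (Section~\ref{sec:packing}). The third maintains the $1$-respecting cuts (Section~\ref{sec:respect}).

\begin{theorem}\label{thm:respect}
Let $G$ be a ternary multigraph with a spanning forest $F$, and let batches change both arbitrarily, provided that $F$ is a spanning forest after each batch. For each tree of $F$ one can maintain, deterministically, a minimum $1$-respecting cut of its component whenever that cut has size at most $k$. A total of $u$ edge changes to $G$ and $F$ takes $(n+u)(k\log n)^{O(1)}$ work, and every batch takes $(k\log n)^{O(1)}$ depth.
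\end{theorem}

\noindent The difficulty is that exchanging one tree edge can change the cut of every edge on a long cycle, each by a different amount. We therefore store no cut values along paths. Instead, we show that a cluster of the tree that may contain small cuts in both of its halves is shielded from the rest of the graph. Such a cluster has $O(k)$ edges, one of which is the best choice \emph{however the graph outside the cluster changes}. We find these edges on first use and keep them until an update touches the cluster.

\myparagraph{Application to the weighted problem}
Karger's sampling theorem extends the result to cuts of any weight.

\begin{theorem}\label{thm:weighted}
Let $1/n\le\eps\le1/2$, and let edge weights be positive integers bounded by a polynomial in $n$. A $(1+\eps)$-approximate minimum cut and a $(1\pm\eps)$-estimate of $\lambda$ can be maintained in $(n+u)(\eps^{-1}\log n)^{O(1)}$ total work and $(\eps^{-1}\log n)^{O(1)}$ depth per batch. The side of any vertex can be queried in $\tO(1)$ time. Each answer is correct with high probability against an oblivious adversary.
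\end{theorem}

\noindent Our work bounds are amortized, while our depth bounds hold in the worst case. The exponents are large, and we have not optimized them. For a static graph, \cite{AB21} remains much faster.

\section{Preliminaries}\label{sec:prelim}

\myparagraph{Model of computation}
We use the work-depth model with concurrent reads. The notation $\tO$ hides powers of $\log n$, and $O^*$ hides powers of $k\log n$. Sorting, prefix sums, batch operations on balanced search trees, and static minimum spanning forests all have deterministic algorithms with near-linear work and $\tO(1)$ depth. We assume that there are no loops, and that $k$ and the number of edges are at most polynomial in $n$. Each edge $f$ has a distinct identifier $\id(f)$ of $r=O(\log n)$ bits. A mixed batch is processed as a batch of deletions followed by a batch of insertions.

\myparagraph{Degree reduction}
Replace each vertex by one base copy and one further copy for each incident edge, which is attached to that copy. Join the copies in a path, in order of identifiers, using $k+1$ parallel edges for each link. The result is ternary. A cut of size at most $k$ cannot separate two copies of a vertex, so the two graphs have the same cuts of size at most $k$. A batch of $b$ updates becomes a batch of $O(kb)$ updates.

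Copies are drawn from a pool of isolated spare vertices, which we ignore when speaking of cuts. When the pool runs out, we at least double it and rebuild everything with one batch of insertions. This does not affect our bounds. From now on all graphs are ternary and $n$ is the size of the pool. In particular, all forests have maximum degree three.

\myparagraph{Covers and projections}
Fix a spanning forest. The \emph{path} of a non-tree edge $f$ is the tree path between its endpoints. We say that $f$ \emph{covers} each edge of this path and \emph{spans} each of its subpaths. A tree edge covered by $c$ edges defines a $1$-respecting cut of size $c+1$, and it is a bridge if and only if $c=0$. The \emph{projection} of a vertex onto a path $Q$ of its tree is the nearest vertex of $Q$. Thus $f$ covers exactly those edges of $Q$ that lie between the projections of its endpoints.

\myparagraph{Rake-compress trees}
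An RC tree~\cite{AABDW20,AB21} is a hierarchy of \emph{clusters} of a forest, whose leaves are the single vertices and edges. A cluster is connected, but it may contain an edge without one of its endpoints. These missing endpoints are its \emph{boundary vertices}. A cluster is nullary, unary, or binary according to whether it has zero, one, or two of them. A non-leaf cluster consists of a \emph{representative} vertex and at most three other children, which have the representative as a boundary vertex.

The \emph{cluster path} $\pi(C)$ of a binary cluster $C$ joins its boundary vertices. The set $V(C)$ of vertices of $C$ consists of those whose projection onto $\pi(C)$ is an inner vertex of $\pi(C)$. If $C$ is not an edge, it has exactly two binary children, whose paths meet at the representative and form $\pi(C)$. A unary cluster has exactly one binary child, and we call the path of that child the \emph{spine} of the unary cluster. A non-leaf nullary cluster is a whole tree and has no binary child. The spines partition the edges of the forest, and the binary clusters along one spine form a binary tree over its edges.

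\begin{lemma}[Anderson and Blelloch~\cite{AB24}]\label{lem:rc}
An RC tree of height at most $h=O(\log n)$ can be built in $\tO(n)$ work, and maintained under batches of $b$ links and cuts in $\tO(b)$ work, deterministically and in $\tO(1)$ depth.
\end{lemma}

\noindent A batch therefore \emph{replaces} only $\tO(b)$ clusters, where we count every ancestor of a changed cluster as replaced. We use the standard read-only queries, each in $\tO(1)$ time. They identify the tree of a vertex, split a path into $O(h)$ cluster paths, split a side of an edge into $O(h)$ clusters, find the $t$-th vertex of a path, and project a vertex onto a path.

\myparagraph{Thorup's minimum cut algorithm}
Given forests $T_1,T_2,\dots$, let the \emph{load} $\ell_j(f)$ be the number of $T_1,\dots,T_j$ that contain $f$. The forests form a \emph{greedy packing} if each $T_j$ is a minimum spanning forest (MSF) for the weights $\ell_{j-1}$. Ties may be broken arbitrarily.

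\begin{lemma}[Thorup~\cite{Tho07}]\label{lem:thorup}
There is a constant $c$ such that, in a connected multigraph with $m\ge2$ edges and minimum cut $\lambda$, every greedy packing of at least $c\lambda^7\log^3m$ trees contains a tree that crosses some minimum cut exactly once.
\end{lemma}

\section{Batched Bridge Finding}\label{sec:bridges}

This section proves Theorem~\ref{thm:bridges}. The edge levels and lazy path labels come from Holm, de Lichtenberg, and Thorup~\cite{HLT01}; see also~\cite{HRT18}. The search for replacement edges follows Acar et al.~\cite{AABD19}. The new step is the repair of the labels after many simultaneous deletions.

\subsection{Labeled forests}

Let $L=\lfloor\log_2 n\rfloor$. Consider a forest whose edges have \emph{labels} in $\{-1,\dots,L\}$. For $0\le i\le L$, an \emph{$i$-block} is a connected component of the edges with label at least $i$, possibly a single vertex. Each vertex holds, for each $i$, an ordered list of \emph{$i$-items}. A \emph{tour} is an ordering of the vertices of each tree in which both sides of every edge are cyclic intervals. A \emph{centroid} of a block $K$ is a vertex whose removal leaves components of at most $|K|/2$ vertices in $K$.

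\begin{lemma}\label{lem:labeled}
In $\tO(b)$ work and $\tO(1)$ depth, one can perform $b$ links, cuts, or item updates, or apply a nondecreasing idempotent map to the labels on the union of $b$ paths. Between updates there is a fixed tour, and the following read-only queries about the $i$-block $K$ of a given vertex $y$ take $\tO(1)$ time:
\begin{enumerate}[label=(\alph*),leftmargin=*,itemsep=0pt]
\item whether a given vertex lies in $K$;
\item the size of $K$, its first vertex in the tour (which serves as its name), and a centroid of $K$;
\item the number of $i$-items of $K$ before a given vertex in the tour, and the $i$-item of $K$ with a given rank.
\end{enumerate}
\end{lemma}

\begin{proof}
Each binary cluster of an RC tree carries a pending nondecreasing map, still to be applied to the labels on its path. The \emph{local} label of an edge of $\pi(C)$ results from applying the pending maps of $C$ and its descendants, lowest first. Every other edge of a cluster lies on a spine inside that cluster, so no map from above affects it.

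A binary cluster stores the least local label on its path. Every cluster also stores two counts for each boundary vertex $a$, level $i$, and threshold $t$. They are the numbers of vertices and of $i$-items in the cluster that can be reached from $a$, using cluster-path edges of local label at least $t$ and other edges of label at least $i$. Under a nondecreasing map, the preimage of $\{x:x\ge t\}$ is again a set of this form. So all stored values can be computed from those of the children in $\tO(1)$ time.

For an update, take the clusters that are replaced, contain a changed item, or occur in the decomposition of a given path, together with their ancestors. There are $\tO(b)$ of them. Push their pending maps to their binary children, from the top down. Then make the changes, placing the given map on the clusters of the decompositions, and recompute the values from the bottom up. By idempotence, it does no harm if an edge receives the map several times.

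A query composes pending maps as it descends, and writes nothing. Query (a) is a path minimum. Next, we can count the vertices and $i$-items of $K$ in any cluster $C$. If a boundary vertex of $C$ lies in $K$, the count is a stored value. If none does and $y\notin C$, it is zero. If $y\in C$, we sum over the children, only one of which contains $y$.

The tour lists the representative of the root cluster and then its unary children. A cluster entered from a boundary vertex $a$ lists its binary child at $a$, then its representative, then its unary children, and last its other binary child, if any. The first child is entered from $a$ and the others from the representative. This is a preorder traversal of the tree, so it is a tour. Rank and selection in $K$ are descents guided by the counts.

For a centroid, start at the root cluster. If some component at the representative holds more than half of $K$, move to the child on that side. The current cluster always contains a centroid, so one is found within $h$ steps.
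\end{proof}

\subsection{The update algorithm}

We keep a spanning forest as a labeled forest. Every non-tree edge has a \emph{level}, initially zero, and the two ends of a level-$i$ edge are stored as $i$-items. A tree edge is \emph{tight} if its label is $-1$, or if it is covered by an edge whose level is at least its label.

\begin{invariant}\label{inv}
Between batches the following hold.
\begin{description}[itemsep=0pt]
\item[Size.] Every $i$-block has at most $n/2^i$ vertices.
\item[Containment.] The endpoints of a level-$i$ edge lie in the same $i$-block.
\item[Tightness.] Every tree edge is tight.
\end{description}
\end{invariant}

\noindent It follows that all levels are less than $L$, and that the bridges are exactly the edges labeled $-1$. So two vertices are $2$-edge-connected if and only if they lie in the same $0$-block.

To insert a batch, compute a spanning forest of the new edges with the current trees contracted, and link its edges with label $-1$. Give the other new edges level $0$, and apply $x\mapsto\max(x,0)$ on their paths. This preserves Invariant~\ref{inv}.

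Deletions use two subroutines. To \emph{promote} a set of level-$i$ edges, raise their level to $i+1$ and apply $x\mapsto\max(x,i+1)$ on their paths. To \emph{scan} a sequence of items for the first one with some property, test prefixes of length $1,2,4,\dots$ in turn. The scan \emph{passes} all items before the one that it finds, or all items if it finds none. If it passes $a$ items, it takes $\tO(a+1)$ work and $\tO(1)$ depth.

Let $D$ be the batch of deletions, and call the endpoints of its edges \emph{terminals}. We remove $D$, cutting its tree edges, and then run two phases.

\myparagraph{Phase 1: reconnecting}
For $i=L-1,\dots,0$, call an $i$-block \emph{small} if it has at most $n/2^{i+1}$ vertices, and repeat the following round until it finds no edge. Every small $i$-block with a terminal scans its $i$-items for an edge that leaves the block. Promote all passed edges. Then compute a spanning forest of the found edges with the $i$-blocks contracted, and link its edges with label $i$.

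\begin{lemma}\label{lem:phase1}
Phase 1 takes $O(\log n)$ rounds per level. It ends with a spanning forest that satisfies Size and Containment. Every edge that is not tight, say with label $j$, lies on a path between two terminals of its $j$-block.
\end{lemma}

\begin{proof}
Call the blocks from before the batch \emph{old}, and consider the processing of level $i$. All links so far, including those of the current round, had level at least $i$ before the batch. They therefore lie inside old $i$-blocks. No label has yet been raised from below $i$. Hence the current $i$-blocks are subsets of old ones and satisfy Size. Promotions enlarge only $(i+1)$-blocks that lie in small $i$-blocks, so they preserve Size too.

The tree edges of label less than $i$ form a forest on the old $i$-blocks. A cycle closed by the new links would thus lie in one old $i$-block and use only labels at least $i$. This is impossible, since the new links form a forest on the current $i$-blocks.

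A level-$i$ edge that leaves an $i$-block joins two parts of one old $i$-block. Both parts contain terminals, and at least one is small. So when a round finds no edge, Containment holds at level $i$, and later steps preserve it. Each round merges every small block that has a leaving edge, so the number of such blocks at least halves. At the end every non-tree edge has both endpoints in one tree, and the forest is spanning.

Now let $g$ have label $j$ and not be tight. Its label was not set by a promotion, since the promoted edge would still cover it. So before the batch, $g$ was a tight tree edge of label $j$ or a non-tree edge of level $j$. In either case it lay on a cycle whose edges all had label or level at least $j$.

Let $X$ be either side of $g$ in its current $j$-block. The cycle has a second edge $g'$ with exactly one endpoint in $X$. If $g'$ is now a tree edge, its label is at least $j$, which is impossible by the definition of $X$. If it is now a non-tree edge, then by Containment it covers $g$, and $g$ is tight. Therefore $g'\in D$, and $X$ contains a terminal.
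\end{proof}

\myparagraph{Phase 2: repairing the labels}
For $i=L-1,\dots,0$, treat all $i$-blocks $K$ with at least two terminals in parallel. Find a centroid $z$ of $K$, and call the $(i+1)$-block of $z$ the \emph{core}. A level-$i$ edge of $K$ is \emph{central} if its path meets the core. We test this by projecting $z$ onto the path.

Arrange the $i$-items of $K$ cyclically in tour order, and put a marker just before the items of each terminal. Scan each gap between consecutive markers from both ends for an item of a central edge. When the scans are finished, do the following in order.
\begin{enumerate}[leftmargin=*,itemsep=0pt]
\item Promote all passed edges.
\item On the paths from one terminal of $K$ to all the others, change label $i$ to $i-1$.
\item Apply $x\mapsto\max(x,i)$ on the paths of the central edges that were found.
\end{enumerate}

\begin{lemma}\label{lem:phase2}
Phase 2 restores Invariant~\ref{inv}.
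\end{lemma}

\begin{proof}
We show that the following holds just before level $i$ is processed. Size and Containment hold, and every edge that is not tight has some label $j\le i$ and lies between two terminals of its $j$-block. Lemma~\ref{lem:phase1} gives the base case, and the case $i=-1$ is the invariant.

\emph{Size.} The path of a passed edge avoids the core. So every $(i+1)$-block that grows lies in one component of $K$ minus the core, and has at most $|K|/2\le n/2^{i+1}$ vertices. The $i$-blocks can only shrink, and the blocks of the other levels do not change.

\emph{Containment.} Only the edges that remain at level $i$ are at risk. Let such an edge $f$ cover an edge $g$ that was lowered in Step 2. We show that Step 3 restores $g$. Let $X$ be the side of $g$ in $K$ that does not contain $z$. Since $g$ had label $i$, the set $X$ is disjoint from the core. The items and markers of $X$ form a cyclic interval, which contains a marker and an item of $f$.

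Suppose that this interval contains no central item. Then every item in it is passed by a scan that starts at a marker in the interval. So $f$ was promoted, a contradiction. Hence the interval contains a central item. Walk from that item to a marker within the interval, stopping at the first marker. The last central item on this walk is found by a scan from that marker. Its edge has an endpoint in $X$ and its path meets the core, so it covers $g$.

\emph{Tightness.} An edge whose label is raised in Step 1 or Step 3 is tight, and a tight edge whose label does not change stays tight. Every other edge of label $i$ lies between two terminals of its $i$-block, so Step 2 lowers it. For $i\ge1$, a lowered edge lies between two terminals of its $(i-1)$-block, and for $i=0$ it becomes tight. The $j$-blocks with $j<i$ are unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bridges}]
A deletion batch has $\tO(1)$ rounds in all, each of depth $\tO(1)$ and with $O(|D|)$ scans. Within a round, an item is passed by at most two scans, and its edge is then promoted. So the work is $\tO(|D|+p)$, where $p$ is the number of promotions. Levels never decrease, so each inserted edge is promoted fewer than $L$ times. An insertion batch of size $b$ takes $\tO(b)$ work and $\tO(1)$ depth.
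\end{proof}

\section{Maintaining the Tree Packing}\label{sec:packing}

A change to one forest changes the loads seen by all later forests, so we must keep such changes from multiplying. Thorup and Karger~\cite{TK00} do this by showing that an update moves all other loads in one direction. We use a batch form of their argument. Since loads are small integers, we can find each MSF with one connectivity structure per weight, an idea of Henzinger and King~\cite{HK99}.

For each $j\le\tau$ we keep an RC tree of $T_j$ and the weights $\ell_{j-1}$. For each $w\in\{0,\dots,\tau\}$ we also keep the \emph{threshold graph} of the edges with $\ell_{j-1}\le w$, using Theorem~\ref{thm:bridges}. A batch updates $T_1,\dots,T_\tau$ in order. Let $\Delta_j$ consist of the edges of the batch and the edges whose weight $\ell_{j-1}$ has changed. We first pass these changes to the threshold graphs of $T_j$, and then use one of two procedures.

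\myparagraph{Increasing weights}
Suppose that all edges of $\Delta_j$ are deleted or become heavier. We keep $T_j\setminus\Delta_j$. Each kept edge is still a lightest edge across its old fundamental cut, so some MSF contains all of them. It suffices to complete the kept forest as in Kruskal's algorithm.

Call the endpoints of $\Delta_j$ terminals. For $w=0,\dots,\tau$, repeat the following round until it finds no edge. Group the terminals by their component in the threshold graph for $w$. Each current tree $X$ looks for a terminal $x\in X$ and a terminal $y\notin X$ in one group. A binary search on the path from $x$ to $y$, in the forest of the threshold graph, then yields an edge of weight at most $w$ that leaves $X$. We add a spanning forest of the edges found.

Whenever an edge $f$ of weight at most $w$ leaves $X$, such a pair $x,y$ exists. Indeed, all edges on the old tree path between the endpoints of $f$ had weight at most $w$. Following this path from either endpoint, along kept edges, leads to a terminal. The two terminals lie in different current trees and are connected through $f$ in the threshold graph. So every tree with such a leaving edge is merged, and $O(\log n)$ rounds suffice for each $w$.

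\myparagraph{Decreasing weights}
Suppose that all edges of $\Delta_j$ are new or become lighter. Every edge outside $T_j\cup\Delta_j$ is still a heaviest edge on its old fundamental cycle. So we may take an MSF of $T_j\cup\Delta_j$. The algorithm of Anderson, Blelloch, and Tangwongsan~\cite{ABT20} finds it by compressing the RC tree to the endpoints of $\Delta_j$ and computing a static MSF. With Lemma~\ref{lem:rc} and a deterministic static algorithm, this takes $\tO(|\Delta_j|)$ work and $\tO(1)$ depth deterministically.

\begin{lemma}\label{lem:packing}
A greedy packing of $\tau$ forests can be maintained deterministically in $\tO((n+u)\tau^{O(1)})$ total work and $\tO(\tau^{O(1)})$ depth per batch. A batch of $b$ updates changes $O(\tau b)$ edges of each forest.
\end{lemma}

\begin{proof}
Use primes for the state after the batch. Consider a batch $D$ of deletions. We claim that $\ell'_j(f)\ge\ell_j(f)$ for all $j$ and all surviving edges $f$. Assume this for $j-1$, so that the procedure for increasing weights applies to $T_j$. If $\ell'_{j-1}(f)>\ell_{j-1}(f)$, the claim for $f$ is immediate. Otherwise $f\notin\Delta_j$, and if $f$ was in $T_j$ then it is kept. This proves the claim. Deletions do not enlarge a spanning forest, so
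\[
\sum_{f\notin D}\bigl(\ell'_j(f)-\ell_j(f)\bigr)\le\sum_{f\in D}\ell_j(f)\le j|D|.
\]
All terms on the left are nonnegative integers, and hence $|\Delta_{j+1}|\le(j+1)|D|$.

For a batch $I$ of insertions, the symmetric induction gives $\ell'_j(f)\le\ell_j(f)$ for all old edges, because no edge outside $\Delta_j$ enters $T_j$. Insertions do not shrink a spanning forest, so these loads drop by at most $j|I|$ in total. Again $|\Delta_{j+1}|\le(j+1)|I|$.

In both cases $T_j$ changes in $O(|\Delta_j|)$ edges, and $\Delta_{j+1}$ can be found among these edges and $\Delta_j$. The costs follow from Theorem~\ref{thm:bridges}.
\end{proof}

\section{Maintaining Minimum $1$-respecting Cuts}\label{sec:respect}

We now prove Theorem~\ref{thm:respect}. We maintain an RC tree of $F$, and seek the tree edge that is covered by the fewest edges, provided that this number is at most $k$.

The recursion will need to disregard a set $Z$ of non-tree edges, which we call \emph{hidden}. The other non-tree edges are \emph{visible}, and $c_Z(g)$ is the number of visible edges that cover $g$. The set $Z$ is only an argument of a query, and hiding it changes no data structure. Different parallel calls can therefore hide different sets. We will always have $|Z|\le s:=28kh$.

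\subsection{Testing a path}

Our first tool either certifies that all edges of a path are heavily covered, or lists the few edges that span the whole path. It applies Theorem~\ref{thm:bridges} to subgraphs chosen by the code of Kautz and Singleton~\cite{KS64}. Decoding prefix by prefix is a standard device in group testing; see, for example,~\cite{NPR11}.

Fix a prime $q\ge2r(s+14k)$ that is at most twice this bound. A \emph{class} is a triple $(j,x,y)$ with $1\le j\le r$ and $x,y\in\mathbb F_q$, and $j$ is its \emph{length}. For a string $\sigma$ of $j$ bits, put
\[
\Gamma(\sigma)=\Bigl\{\bigl(j,\;x,\;\textstyle\sum_{a=1}^{j}\sigma_ax^{a-1}\bigr):x\in\mathbb F_q\Bigr\}.
\]
This set has $q$ classes, and distinct strings of the same length share fewer than $r$ classes. A non-tree edge \emph{belongs} to the classes in $\Gamma(\sigma)$ for each nonempty prefix $\sigma$ of its identifier. For every class $\gamma$ we maintain, by Theorem~\ref{thm:bridges}, the graph $G_\gamma$ that consists of $F$ and the edges that belong to $\gamma$. There are $rq^2=O^*(1)$ such graphs.

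\begin{definition}
A class is \emph{masked} if a hidden edge belongs to it. A class $\gamma$ \emph{blocks} a nonempty tree path $Q$ if it is not masked and no edge of $Q$ is a bridge of $G_\gamma$. The path $Q$ is \emph{$t$-open} if, for each $j$, at most $tq$ classes of length $j$ block it.
\end{definition}

\noindent No edge of $Q$ is a bridge of $G_\gamma$ exactly when the ends of $Q$ are $2$-edge-connected in $G_\gamma$. So we can test openness in $O^*(1)$ time.

\begin{lemma}\label{lem:open}
Let $|Z|\le s$ and $1\le t\le7k$.
\begin{enumerate}[label=(\alph*),leftmargin=*,itemsep=0pt]
\item If $c_Z(g)\le t$ for some edge $g$ of $Q$, then $Q$ is $t$-open.
\item A path that contains a $t$-open path is $t$-open.
\item If $Q$ is $t$-open, then at most $2t$ visible edges span $Q$, and they can be listed in $O^*(1)$ time.
\end{enumerate}
\end{lemma}

\begin{proof}
A class that blocks $Q$ contains a visible edge that covers $g$. Each edge belongs to $q$ classes of each length, which gives (a). A class that blocks a path also blocks its subpaths, which gives (b).

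For (c), call a string $\sigma$ a \emph{suspect} if every class in $\Gamma(\sigma)$ is masked or blocks $Q$. If an edge spans $Q$, then every nonempty prefix of its identifier is a suspect. Suppose that $2t+1$ suspects of one length are not prefixes of hidden identifiers. Each has at least $q-r(s+2t)\ge q/2$ classes that are not masked and are not shared with any of the other $2t$. All these classes block $Q$, and there are more than $tq$ of them, a contradiction.

At length $r$, this shows that at most $2t$ visible edges span $Q$. It also shows that there are at most $2t+s$ suspects of each length. Starting from the empty string, extend the current strings by one bit in both ways and keep the suspects. After $r$ steps, look up the resulting identifiers and keep the visible edges that span $Q$.
\end{proof}

\noindent Applied to a path with one edge $g$, the lemma either shows that $c_Z(g)>k$ or computes $c_Z(g)$ exactly.

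\subsection{Searching a spine}

\myparagraph{High-level idea}
To find the least covered edge on a cluster path, we test its two halves. If only one is open, we descend into it. If both are open, we cannot afford to descend into both. But then few edges enter the cluster on one side and reach across the middle. This confines all lightly covered edges to a window around the middle, in which only $O(k)$ edges from outside the cluster attach. Between consecutive attachment points, the outside adds the same amount to every cover. So one edge from each such segment is all we need to remember.

\myparagraph{Implementation}
Algorithm~\ref{alg} gives the details. A non-leaf binary cluster may hold a \emph{summary}, which is a set of edges of its path. A summary is erased when its cluster is replaced, or when an edge with an endpoint in the cluster is inserted, is deleted, enters $F$, or leaves $F$. Prefixes and suffixes refer to an arbitrary direction of $\pi(C)$.

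\begin{algorithm}[h]
\caption{Finding the least covered edge on a subpath $Q$ of a spine}\label{alg}
\small
\begin{algorithmic}[1]
\Procedure{Min}{$Q,Z$}
  \State Split $Q$ into $O(h)$ cluster paths $\pi(C_1),\pi(C_2),\dots$
  \State $R\gets\bigcup_i\textsc{Probe}(C_i,Z)$, computed in parallel
  \State \Return the $g\in R$ with $c_Z(g)\le k$ that minimizes $(c_Z(g),\id(g))$, or $\bot$ if there is none
\EndProcedure
\Procedure{Probe}{$C,Z$}
  \If{$C$ is a single edge $g$} \Return $\{g\}$ \EndIf
  \State Let $A$ and $B$ be the binary children of $C$
  \If{neither $\pi(A)$ nor $\pi(B)$ is $k$-open} \Return $\emptyset$ \EndIf
  \If{exactly one is $k$-open, say $\pi(A)$} \Return $\textsc{Probe}(A,Z)$ \EndIf
  \If{$C$ has no summary} $\textsc{Build}(C,Z)$ \EndIf
  \State \Return the summary of $C$
\EndProcedure
\Procedure{Build}{$C,Z$}
  \State $P\gets$ the shortest $7k$-open prefix of $\pi(C)$; \ $P'\gets$ the shortest $7k$-open suffix
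  \State $W\gets$ the subpath from the last edge of $P$ to the first edge of $P'$, inclusive
  \State $Y\gets$ the visible edges that span $P$ or span $P'$
  \State Split $W$ into \emph{segments} at the representative of $C$ and wherever an endpoint of an edge in $Y$ projects
  \State Store $\{\textsc{Min}(S,Z\cup Y):S\text{ is a segment}\}\setminus\{\bot\}$, computed in parallel, as the summary of $C$
\EndProcedure
\end{algorithmic}
\end{algorithm}

When \textsc{Build} is called, both halves of $\pi(C)$ are $k$-open and hence $7k$-open. So $P$ lies in one half and $P'$ in the other, and the \emph{window} $W$ is well defined. By Lemma~\ref{lem:open}(b), binary search finds $P$ and $P'$. By Lemma~\ref{lem:open}(c), $|Y|\le28k$, so there are $O(k)$ segments. Each segment lies in one half of $\pi(C)$, and the recursive calls therefore involve only proper descendants of $C$. Top-level calls have $Z=\emptyset$. Thus calls to \textsc{Build} are nested at most $h$ deep, and the hidden sets have size at most $s$.

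Every call $\textsc{Min}(Q,Z)$ has the following property.
\begin{equation}\label{eq:legal}
\text{No endpoint of a hidden edge projects to an inner vertex of $Q$.}
\end{equation}
This is trivial at the top level. In a recursive call, it is inherited for $Z$ and holds for $Y$ by the choice of segments. Consequently, during $\textsc{Probe}(C,Z)$ or $\textsc{Build}(C,Z)$, every non-tree edge with an endpoint in $V(C)$ is visible.

Call a non-tree edge \emph{internal} to $C$ if both its endpoints are in $V(C)$, and \emph{outgoing} if exactly one is. An outgoing edge \emph{attaches} at the projection of that endpoint onto $\pi(C)$. Let $c_{\mathrm{int}}(g)$ be the number of internal edges that cover $g$. While a summary exists, the internal edges, the outgoing edges, and their attachment points are fixed. Everything else may change, including the end of $\pi(C)$ through which an outgoing edge leaves. At all times, the edges of $\pi(C)$ that are covered by a non-internal edge form a prefix or a suffix, possibly empty.

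\begin{lemma}\label{lem:segments}
In $\textsc{Build}(C,Z)$, we have $c_{Z\cup Y}(g)=c_{\mathrm{int}}(g)$ for every edge $g$ of $W$. No outgoing edge attaches at an inner vertex of a segment.
\end{lemma}

\begin{proof}
A visible non-internal edge that covers $g\in W$ spans a prefix or a suffix containing $g$. It therefore spans $P$ or $P'$ and lies in $Y$. Conversely, every edge of $Y$ covers the first or last edge of $\pi(C)$, so it is not internal. This proves the first claim. An outgoing edge that attaches at an inner vertex of $W$ covers an edge of $W$ next to that vertex. Hence it lies in $Y$, and $W$ is split there.
\end{proof}

\noindent The next lemma is the reason that a summary survives changes elsewhere in the graph.

\begin{lemma}\label{lem:window}
Suppose that $\textsc{Probe}(C,Z)$ finds both halves of $\pi(C)$ to be $k$-open, and returns a summary that was built with window $W$. Then every edge $g$ of $\pi(C)$ with $c_Z(g)\le k$ lies in $W$.
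\end{lemma}

\begin{proof}
We compare two situations: \emph{then}, when the summary was built, and \emph{now}. Each has its own graph, forest, and hidden set. In both, the two halves are $k$-open, so each half is spanned by at most $2k$ visible edges. By symmetry, assume that $g\in\pi(A)$ and that $\pi(A)$ is the left half.

Consider an edge $f$ that was visible and covered $g$ then. At most $4k$ such edges spanned $\pi(A)$ or $\pi(B)$. Suppose that $f$ did not. If $f$ is internal, it covers $g$ now. Otherwise, what it covered was not a suffix, because a suffix containing $g$ contains $\pi(B)$. So it covered a proper prefix of $\pi(A)$ containing $g$. This means that $f$ is outgoing and attaches at an inner vertex of $\pi(A)$, to the right of $g$.

Such an edge is still present and visible now, and attaches at the same vertex. If it now leaves to the left, it covers $g$. If it now leaves to the right, it spans $\pi(B)$, and there are at most $2k$ such edges. Altogether, the number of visible edges that covered $g$ then is at most
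\[
4k+c_Z(g)+2k\le7k.
\]
By Lemma~\ref{lem:open}(a), the prefix ending with $g$ and the suffix starting with $g$ were both $7k$-open then. So they contain $P$ and $P'$ respectively, and $g\in W$.
\end{proof}

\begin{lemma}\label{lem:min}
Let $g^*$ minimize $(c_Z(g),\id(g))$ over the edges of $Q$. Then $\textsc{Min}(Q,Z)$ returns $g^*$ if $c_Z(g^*)\le k$, and $\bot$ otherwise.
\end{lemma}

\begin{proof}
We use induction on the time at which calls finish. The set $R$ contains only edges of $Q$, and these are evaluated by Lemma~\ref{lem:open}. So it suffices to show that $g^*\in R$ when $c_Z(g^*)\le k$.

Every path containing $g^*$ is $k$-open. Hence the probe that starts at the cluster path containing $g^*$ never descends away from it. That probe ends at $g^*$ itself, or at a cluster $C$ with $g^*\in\pi(C)$ and both halves $k$-open. In the second case, Lemma~\ref{lem:window} places $g^*$ in some segment $S$ used to build the summary of $C$.

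By Lemma~\ref{lem:segments}, each outgoing edge covers all of $S$ or none of it, whichever way it now leaves. The same holds for each edge with no endpoint in $V(C)$. So $c_Z-c_{\mathrm{int}}$ is a nonnegative constant on $S$. Therefore $g^*$ minimizes $(c_{\mathrm{int}}(g),\id(g))$ on $S$, and $c_{\mathrm{int}}(g^*)\le k$. By Lemma~\ref{lem:segments} and induction, the call to \textsc{Min} on $S$ returned $g^*$, which is thus in the summary.
\end{proof}

\subsection{Processing a batch}

\begin{proof}[Proof of Theorem~\ref{thm:respect}]
Each unary cluster stores the result of \textsc{Min} on its spine with $Z=\emptyset$. Each cluster also stores the best such result among itself and its descendants. The spines partition the tree edges, so the root cluster of each tree holds the required answer.

Given $b$ edge changes, first update the RC tree and all graphs $G_\gamma$. Call a cluster \emph{dirty} if it was replaced or contains an endpoint of a changed edge. There are $\tO(b)$ dirty clusters, and their ancestors are dirty. Erase their summaries. Call \textsc{Min} on the spines of all dirty unary clusters in parallel, and then recompute the best results of the dirty clusters from the bottom up.

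Consider an edge on the spine of a unary cluster that is not dirty. One side of this edge lies entirely in the cluster. Neither that side nor its incident edges have changed, so its cut is unchanged. With Lemma~\ref{lem:min}, this shows that all stored results are correct.

A summary is built at most once initially and once for each time that its cluster becomes dirty. So there are $\tO(n+u)$ calls to \textsc{Build} in total. Each makes $O(k)$ calls to \textsc{Min}, and there are $\tO(u)$ top-level calls. Apart from nested calls to \textsc{Build}, a call to \textsc{Min} makes $O(h^2)$ openness tests and evaluates $O(kh)$ edges, in $O^*(1)$ time. The remaining work of \textsc{Build} is also $O^*(1)$. The graphs $G_\gamma$ cost $O^*(n+u)$ in total by Theorem~\ref{thm:bridges}.

Calls that run in parallel work on edge-disjoint paths, so they touch different summaries. They only read all other structures. The nesting depth is at most $h$, and hence a batch has depth $O^*(1)$.
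\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply the degree reduction, and let $\bar m=n^{O(1)}$ bound the number of edges. Maintain a greedy packing of $\tau=\lceil ck^7\log^3\bar m\rceil$ forests by Lemma~\ref{lem:packing}, and apply Theorem~\ref{thm:respect} to each of them. The number of edges in $T_1$ tells us whether the graph is connected. If it is not, we report the empty cut, with the component of a fixed vertex as one side.

Otherwise, take the smallest of the maintained $1$-respecting cuts. If $\lambda\le k$, this is a minimum cut by Lemma~\ref{lem:thorup}, and Lemma~\ref{lem:open}(c) lists its non-tree edges. If $\lambda>k$, no cut of size at most $k$ is found. Each update causes $O^*(1)$ changes to each forest, so the bounds follow. The side of a vertex is found by projecting it onto the tree edge of the cut.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
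We use the standard reduction, as in~\cite{Tho07,EHL26}. View an edge of weight $w$ as $w$ unit edges, and let $\delta=\eps/4$. Karger's sampling theorem~\cite{Kar99} states the following. For every $d$ there is a constant $c'$ such that, if each unit edge is kept independently with probability $p$ and $p\lambda\ge c'\delta^{-2}\log n$, then with probability $1-O(n^{-d})$ every cut is within a factor $1\pm\delta$ of its expectation.

Let $k=\lceil4c'\delta^{-2}\log n\rceil$. For $i=0,1,\dots,O(\log n)$, maintain by Theorem~\ref{thm:main} a multigraph $H_i$ in which an edge of weight $w$ has $\min\{k+1,\mathrm{Bin}(w,2^{-i})\}$ copies. The multiplicity is drawn when the edge is inserted. It can be sampled in $O^*(1)$ time, with inverse polynomial error as small as desired, by computing its $k+2$ point probabilities. Capping multiplicities at $k+1$ does not change the cuts of size at most $k$. We report the minimum cut of the first $H_i$ that has a cut of size at most $k$, and multiply its size by $2^i$.

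If $\lambda\le k$, then $i=0$ and the answer is exact. Otherwise, let $i^*$ be the least index with $2^{-i^*}\lambda\le k/2$. For all $i\le i^*$ we have $2^{-i}\lambda>k/4$, so with high probability the sampling theorem applies to all these samples. Then $H_{i^*}$ has a cut of size at most $(1+\delta)k/2\le k$, and the chosen index is at most $i^*$. The estimate is therefore within a factor $1\pm\delta$ of $\lambda$. The reported cut has weight at most $\frac{1+\delta}{1-\delta}\lambda\le(1+\eps)\lambda$.
\end{proof}

\section{Conclusion}

Minimum cuts of polylogarithmic size can be maintained exactly and deterministically with polylogarithmic work per update and polylogarithmic depth per batch. With sampling, the same bounds hold for $(1+\eps)$-approximate minimum cuts of any weight. We do not obtain these bounds for exact cuts of unrestricted size, and we do not derandomize Theorem~\ref{thm:weighted}. The latter appears to need progress on deterministic sparsification. Inserting heavy spanning trees on a set and on its complement makes the cut of that set the minimum cut, so such an algorithm could estimate arbitrary cuts of a dense graph in $\tO(n)$ amortized work each, after near-linear preprocessing.

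{\footnotesize
\begin{thebibliography}{99}
\bibitem{AABD19} U. Acar, D. Anderson, G. Blelloch, and L. Dhulipala. Parallel batch-dynamic graph connectivity. SPAA 2019.
\bibitem{AABDW20} U. Acar, D. Anderson, G. Blelloch, L. Dhulipala, and S. Westrick. Parallel batch-dynamic trees via change propagation. ESA 2020.
\bibitem{AB21} D. Anderson and G. Blelloch. Parallel minimum cuts in $O(m\log^2 n)$ work and low depth. SPAA 2021. arXiv:2102.05301.
\bibitem{AB24} D. Anderson and G. Blelloch. Deterministic and low-span work-efficient parallel batch-dynamic trees. SPAA 2024.
\bibitem{ABT20} D. Anderson, G. Blelloch, and K. Tangwongsan. Work-efficient batch-incremental minimum spanning trees with applications to the sliding-window model. SPAA 2020.
\bibitem{dVC25} T. de Vos and A. Christiansen. Tree-packing revisited: Faster fully dynamic min-cut and arboricity. SODA 2025. arXiv:2405.09141.
\bibitem{EHL25} A. El-Hayek, M. Henzinger, and J. Li. Fully dynamic approximate minimum cut in subpolynomial time per operation. SODA 2025. arXiv:2412.15069.
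\bibitem{EHL26} A. El-Hayek, M. Henzinger, and J. Li. Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time. SODA 2026. arXiv:2512.13105.
\bibitem{GMW20} P. Gawrychowski, S. Mozes, and O. Weimann. Minimum cut in $O(m\log^2 n)$ time. ICALP 2020.
\bibitem{GG18} B. Geissmann and L. Gianinazzi. Parallel minimum cuts in near-linear work and low depth. SPAA 2018.
\bibitem{GHNSTW23} G. Goranci, M. Henzinger, D. Nanongkai, T. Saranurak, M. Thorup, and C. Wulff-Nilsen. Fully dynamic exact edge connectivity in sublinear time. SODA 2023.
\bibitem{HK99} M. Henzinger and V. King. Randomized fully dynamic graph algorithms with polylogarithmic time per operation. J. ACM 46(4), 1999.
\bibitem{HLRW24} M. Henzinger, J. Li, S. Rao, and D. Wang. Deterministic near-linear time minimum cut in weighted graphs. SODA 2024.
\bibitem{HLT01} J. Holm, K. de Lichtenberg, and M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. J. ACM 48(4), 2001.
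\bibitem{HRT18} J. Holm, E. Rotenberg, and M. Thorup. Dynamic bridge-finding in $\tO(\log^2 n)$ amortized time. SODA 2018.
\bibitem{JST24} W. Jin, X. Sun, and M. Thorup. Fully dynamic min-cut of superconstant size in subpolynomial time. SODA 2024.
\bibitem{Kar99} D. Karger. Random sampling in cut, flow, and network design problems. Math. Oper. Res. 24(2), 1999.
\bibitem{Kar00} D. Karger. Minimum cuts in near-linear time. J. ACM 47(1), 2000.
\bibitem{KS64} W. Kautz and R. Singleton. Nonrandom binary superimposed codes. IEEE Trans. Inform. Theory 10(4), 1964.
\bibitem{KK26} Y. Kenneth-Mordoch and R. Krauthgamer. Fully dynamic edge connectivity in $\tO(n^{12/13})$ time. arXiv:2607.10689, 2026.
\bibitem{MPY26} S. Meierhans, M. Probst Gutenberg, and Y.-C. Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. arXiv:2610.00491, 2026.
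\bibitem{NPR11} H. Ngo, E. Porat, and A. Rudra. Efficiently decodable error-correcting list disjunct matrices and applications. ICALP 2011.
\bibitem{Tho07} M. Thorup. Fully-dynamic min-cut. Combinatorica 27(1), 2007. Preliminary version in STOC 2001.
\bibitem{TK00} M. Thorup and D. Karger. Dynamic graph algorithms with applications. SWAT 2000.
\bibitem{TDS22} T. Tseng, L. Dhulipala, and J. Shun. Parallel batch-dynamic minimum spanning forest and the efficiency of dynamic agglomerative graph clustering. SPAA 2022.
\end{thebibliography}
}

\end{document}
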